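\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Exact Upper Tail Asymptotics for the Largest Eigenvalue of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Let $H$ be an $n\times n$ real Wigner matrix with sub-Gaussian entries and limiting spectrum $[-2,2]$, and let $H_0$ be a GOE matrix. Let $\kappa$ be the average fourth cumulant of the off-diagonal entries of $\sqrt nH$, and let $\sigma^2$ be the average variance of its diagonal entries. We prove that the largest eigenvalues satisfy, for $E=\theta+\theta^{-1}$ with $\theta\ge1$,
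\[
\frac{\P(\lambda_1(H)>E)}{\P(\lambda_1(H_0)>E)}=\exp\Big\{\frac{\kappa}{16}(3\theta^4-2-\theta^{-4})+\frac{\sigma^2-2}{8}(3\theta^2-2-\theta^{-2})\Big\}+o(1).
\]
This holds for every $E\ge2$ if the entries are sharp sub-Gaussian, for example Rademacher, and on an interval $[2,E_*)$ in general. The known large deviation principles determine this ratio only up to a factor $e^{o(n)}$. For $E=2+xn^{-2/3}$ with $0\le x\le\varepsilon n^{2/3}$, we prove that the ratio is $1+O((1+x)^{1/2}n^{-1/3})$. The resulting Cram\'er range $x=o(n^{2/3})$ cannot be enlarged. The proof rests on a global change of measure that acts on each row as a quadratic exponential tilt, and on a sign symmetry that removes the third moments.

\medskip
\noindent{\bf AMS 2020 subject classification:} 60B20, 60F10

\noindent{\bf Keywords and phrases:} Change of measure, Cram\'er-type moderate deviations, largest eigenvalue, sharp large deviations, Wigner matrices.

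\section{Introduction and Main Result}

Let $H=n^{-1/2}(X_{ij})_{i,j\le n}$ be a real symmetric matrix in which the $X_{ij}$, $i\le j$, are independent and centered. Their laws may depend on $n$, $i$ and $j$. Suppose that for some $K\ge1$ and all $t\in\mathbb R$,
\begin{equation}\label{ass}
\E X_{ij}^2=1,\quad \E e^{tX_{ij}}\le e^{Kt^2/2}\quad(i<j),\qquad \E e^{tX_{ii}}\le e^{Kt^2}.
\end{equation}
The entries are called \emph{sharp sub-Gaussian} if $K=1$. Examples are Rademacher matrices and the GOE matrix $H_0$, whose entries are Gaussian with $\E X_{ii}^2=2$. Write $\lambda_1$ for the largest eigenvalue and $p_n(E)=\P(\lambda_1(H_0)>E)$. Edge universality (\citealp{TW}; \citealp{Sosh}; \citealp{EYY}) gives
\begin{equation}\label{univ}
\sup_{x\ge0}\big|\P(\lambda_1(H)>2+xn^{-2/3})-p_n(2+xn^{-2/3})\big|\to0,
\end{equation}
and \citet{SX} obtained the rate $n^{-1/3+o(1)}$.

An absolute error says little about the tail, since by \citet{LR}
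\begin{equation}\label{LR}
C^{-1}e^{-Cx^{3/2}}\le p_n(2+xn^{-2/3})\le Ce^{-x^{3/2}/C},\qquad 0\le x\le n^{2/3}.
\end{equation}
\citet{FS} extended the upper bound to symmetric sub-Gaussian entries, and \citet{BBBK} found the optimal exponent for $\beta$-ensembles. \citet{EX} asked how far the Tracy--Widom tail describes Wigner matrices. Assuming only bounded moments, they compared $H$ with $H_0$ on events of polynomially small probability, and obtained the upper bound $Cx^{-3/4}e^{-2x^{3/2}/3}$ for $1\le x=O((\log n)^{2/3})$.

At the other end, for fixed $E>2$, consider the estimate
\begin{equation}\label{LDP}
\P(\lambda_1(H)>E)=e^{-nI(E)+o(n)},\qquad I(E)=\frac12\int_2^E\sqrt{u^2-4}\,du.
\end{equation}
It is due to \citet{BDG} for the GOE and to \citet{GH} for $K=1$. \citet{AGH} proved it near $2$ for a class of symmetric laws with $K<2$. \citet{CDG} treated general sub-Gaussian laws. Under mild conditions, they showed that \eqref{LDP} holds near $2$, and fails for large $E$ unless the law is sharp sub-Gaussian.

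There is thus a gap. Once the probability is smaller than every power of $n$, these results do not determine the order of $\P(\lambda_1(H)>E)/p_n(E)$. For fixed $E$, the ratio is known only up to a factor $e^{o(n)}$, even for Rademacher matrices. For sums of independent variables, the corresponding questions are answered by the theorems of Cram\'er and of Bahadur and Rao. We prove analogues of both.

For $z\ge2$, let $\theta(z)=(z+\sqrt{z^2-4})/2$ and $m(z)=1/\theta(z)$. Then $m$ is the Stieltjes transform of the semicircle law, $z=\theta+m$ and $2I'=\theta-m$. Put
\[
\kappa_n=\binom n2^{-1}\sum_{i<j}(\E X_{ij}^4-3),\qquad \sigma_n^2=\frac1n\sum_i\E X_{ii}^2 .
\]

\begin{theorem}\label{main}
Assume \eqref{ass}. There are constants $\varepsilon,C>0$ and $E_*\in(2,\infty]$, depending only on $K$, with the following properties.

{\rm(a)} For $0\le x\le\varepsilon n^{2/3}$,
\begin{equation}\label{cramer}
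\left|\frac{\P(\lambda_1(H)>2+xn^{-2/3})}{p_n(2+xn^{-2/3})}-1\right|\le\frac{C(1+x)^{1/2}}{n^{1/3}}.
\end{equation}

{\rm(b)} Uniformly for $E$ in compact subsets of $[2,E_*)$, with $\theta=\theta(E)$,
\begin{equation}\label{exact}
\frac{\P(\lambda_1(H)>E)}{p_n(E)}=\exp\Big\{\frac{\kappa_n}{16}(3\theta^4-2-\theta^{-4})+\frac{\sigma_n^2-2}{8}(3\theta^2-2-\theta^{-2})\Big\}+o(1).
\end{equation}
If $K=1$, then $E_*=\infty$. If $1<K<2$, then $E_*\ge\sqrt{K-1}+1/\sqrt{K-1}$.
\end{theorem}

\begin{remark}
For fixed $E>2$, the GOE tail is known explicitly (\citealp{For}; \citealp{BN}):
\[
p_n(E)\sim(2\pi n\theta)^{-1/2}(E^2-4)^{-3/4}e^{-nI(E)}.
\]
Our proof does not use this formula. Together with \eqref{exact}, it shows that if all $X_{ij}$ are Rademacher, then for every $E>2$,
\[
\P(\lambda_1(H)>E)\sim\frac{\exp\{-(3\theta^4+3\theta^2-4-\theta^{-2}-\theta^{-4})/8\}}{\sqrt{2\pi n\theta}\,(E^2-4)^{3/4}}\,e^{-nI(E)}.
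\]
In contrast with sums of independent variables, there is no lattice correction, and third moments do not appear in \eqref{exact}.
\end{remark}

\begin{remark}
As $E\downarrow2$, the exponent in \eqref{exact} equals $(\kappa_n+\sigma_n^2-2)\sqrt{E-2}+O(E-2)$. Suppose that $\kappa_n+\sigma_n^2-2$ stays away from zero. Then the order in \eqref{cramer} is attained at $x=\delta n^{2/3}$ for every small $\delta>0$. Hence the range $x=o(n^{2/3})$ in which the ratio tends to $1$ is optimal.
\end{remark}

\begin{remark}
By \citet{CDG}, some restriction on $E$ is necessary for laws that are not sharp sub-Gaussian. For such laws we do not claim that $[2,E_*)$ is the largest interval on which \eqref{exact} holds.
\end{remark}

Section~\ref{s2} constructs the change of measure and proves an expansion under it. Section~\ref{s3} deduces Theorem~\ref{main}. The lemmas are proved in Section~\ref{s4}, except for one about the GOE, which is proved in the appendix.

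The letters $c$ and $C$ denote positive constants that may change from line to line. We take $n$ large throughout; for bounded $n$, \eqref{cramer} follows from \eqref{LR}.

\section{A Change of Measure by the Soft Edge}\label{s2}

Let $M$ be a real symmetric matrix of size at most $n$, with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ and resolvent $G_M(z)=(z-M)^{-1}$. We write $M^{(i)}$ and $M^{(ij)}$ for the minors with the indicated rows and columns deleted, and $M^{[ij]}$ for $M$ with the entries $(i,j)$ and $(j,i)$ set to zero. Let $\Delta_{ij}$ have ones in these positions and zeros elsewhere, and let $\partial_{ij}$ be the derivative in the direction $\Delta_{ij}$.

For $0<b\le3/2$, the \emph{soft edge} $\Lambda_b(M)$ is the unique $z>\lambda_1(M)$ with $\tr G_M(z)=bn$. It is real analytic in $M$. The definition and interlacing give
\begin{equation}\label{basic}
\frac1{bn}\le\Lambda_b(M)-\lambda_1(M)\le\frac1b,\qquad\Lambda_b(M^{(i)})\le\Lambda_b(M).
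\end{equation}

\paragraph{Proof Strategy.}
We take the general idea of tilting from the scheme of \citet{FLS} for quadratic forms of sums of random vectors. To estimate $\P(|W|>x)$, they start from a single global tilt $e^{h|W|^2}$ with $h=\frac12-\frac1{2x^2}$, and control it through an auxiliary Gaussian vector. They then expand under the changed measure and cancel the leading correction by symmetry.

We tilt the law of the matrix by a function of $n\Lambda_b$. Given a minor, the change in $\Lambda_b$ caused by the remaining row is controlled by a quadratic form in that row. Gaussian linearization gives the sharp exponential rate for this form (Lemma~\ref{row}). In the limit, the tilt $e^{nI'(E)\Lambda_b}$ acts on the projection $\xi$ of the row on the top eigenvector as $\exp\{(\frac12-\frac1{2\theta^2})\xi^2\}$, which is their tilt with $x=\theta$. Since the tilt is integrable row by row, we can expand with errors proportional to the total weight, however small that weight is. The third-order terms would be of relative size $\sqrt n$, but they cancel by symmetry (see \eqref{third}). The remaining terms are of relative order one and produce the constant in \eqref{exact}.

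Several tools come from elsewhere. The soft edge and the estimate of its increments by quadratic forms originate in the barrier method of \citet{BSS} and \citet{SV}. Gaussian linearization of sub-Gaussian quadratic forms is classical; see \citet{HKZ}. The interpolation and its combination with Gronwall's inequality follow \citet{KY}. Comparisons that keep track of a small probability appear in \citet{EX}, and regularized eigenvalues in \citet{LLM}. Our symmetry argument plays the role of the expansion of unmatched indices in \citet{SX}.

\bigskip

For $s\in[0,1]$, let $H_s$ have independent entries up to symmetry, each with the law of the corresponding entry of $H$ with probability $s$ and of $H_0$ with probability $1-s$. Then $H_1$ has the law of $H$, and $H_s$ satisfies \eqref{ass}.

We also need to modify two rows of $H_s$. Consider the $n\times n$ symmetric matrices $M$ with independent centered entries such that $\sqrt nM$ satisfies the exponential bounds in \eqref{ass} and has off-diagonal variances at most $1$, and such that $M^{(ij)}$ has the law of $H_s^{(ij)}$ for some $i\ne j$. We call $i$ and $j$ the \emph{free indices}. Let $\cW_s$ consist of these matrices and of their minors with one or both free indices deleted. Put $\cW=\bigcup_s\cW_s$.

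Let $c_K\in(0,1/2]$ be the constant, depending only on $K$, that is fixed in the proof of Lemma~\ref{row}. Choose parameters
\begin{equation}\label{par}
0<b\le\tfrac32,\qquad z_0\ge1.9,\qquad 0<a<r(b,z_0):=\max\Big\{c_K,\frac12\Big(\frac{z_0}K-b\Big)\Big\},
\end{equation}
and a level $E\ge z_0+1/n$, which may depend on $n$. Let $\omega:\mathbb R\to(0,1]$ be smooth, with $|\omega'|\le a\omega$ and $|\omega^{(k)}|\le C_k\omega$ for all $k$. Define
\[
Y(M)=n(\Lambda_b(M)-E),\qquad w(M)=\omega(Y(M))\,1_{\{\Lambda_b(M)\ge z_0\}}.
\]
The changed measure is $w\,d\P$. The error caused by the truncation at $z_0$ is measured by
\[
\beta_n=e^{-n^{3/2}}+\sup_{M\in\cW,\,i}\E\big[w(M);\ \Lambda_b(M^{(i)})<z_0+1/n\big].
\]

A \emph{test function} is a bounded smooth $f$ with $|f^{(k)}|\le C_k\omega$ for $k\ge1$, and $|f|\le C_0\omega$ on $(-\infty,0]$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put
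\[
F_f(M)=f(Y(M))\,\chi\big(n(\Lambda_b(M)-z_0)\big).
\]
In this section, constants depend only on $K$, the $C_k$, an upper bound for $z_0$, and positive lower bounds for $b$ and $r(b,z_0)-a$.

\begin{proposition}\label{prop}
Let $f$ be a test function, $F=F_f$ and $A_s=\E w(H_s)+n^C\beta_n$. Then
\begin{equation}\label{expand}
\begin{split}
\frac d{ds}\E F(H_s)={}&\frac1{24n^2}\sum_{i<j}(\E X_{ij}^4-3)\,\E\,\partial_{ij}^4F(H_s^{[ij]})\\
&+\frac1{2n}\sum_i(\E X_{ii}^2-2)\,\E\,\partial_{ii}^2F(H_s^{[ii]})+O(n^{-1/2}A_s),
\end{split}
\end{equation}
and the right-hand side is $O(A_s)$. Moreover,
\begin{equation}\label{gron}
\sup_{M\in\cW}\E w(M)\le C\big(\E w(H_0)+n^C\beta_n\big).
\end{equation}
\end{proposition}

The proof uses two lemmas. With $G=G_M(\Lambda_b(M))$, set
\[
\Gamma_i(M)=1+G_{ii}+\frac{n(G^2)_{ii}}{\tr G^2}.
\]
We always have $\Gamma_i\le4n$.

\begin{lemma}\label{row}
Let $M\in\cW$, let $i$ be any of its indices, and let $0<a'<r(b,z_0)$. There is a random variable $T_i\ge1$ such that, on the event $\{\Lambda_b(M^{(i)})\ge z_0\}$,
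\[
0\le Y(M)-Y(M^{(i)})\le T_i,\qquad\Gamma_i(M)\le CT_i^4,\qquad\P(T_i>y\mid M^{(i)})\le Ce^{-a'y}\quad(y\ge0).
\]
Here $C$ depends only on $K$, an upper bound for $z_0$, and positive lower bounds for $b$ and $r(b,z_0)-a'$.
\end{lemma}

\begin{lemma}\label{der}
Let $\partial^\alpha$ be a product of $l\ge1$ derivatives $\partial_{ij}$ whose indices lie in a set $J$. Then $|\partial^\alpha Y(M)|\le C\max_{i\in J}\Gamma_i(M)^C$, where $C$ depends only on $l$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop}]
\emph{Step 1: moments under the changed measure.}
On $\{\Lambda_b(M^{(i)})\ge z_0\}$, the ratio $w(M)/w(M^{(i)})$ lies between $e^{-aT_i}$ and $e^{aT_i}$. Let $X$ be any variable that is independent of $M^{(i)}$ and satisfies one of the exponential bounds in \eqref{ass}. Apply Lemma~\ref{row} with $a'$ halfway between $a$ and $r(b,z_0)$. By H\"older's inequality, on this event and for fixed $p\ge0$,
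\begin{equation}\label{cond}
c\,w(M^{(i)})\le\E[w(M)\mid M^{(i)}],\qquad\E\big[(\Gamma_i^p+|X|^p)\,w(M)\mid M^{(i)}\big]\le C\,w(M^{(i)}).
\end{equation}
Hence $c\,\E w(M^{(i)})\le\E w(M)\le C\E w(M^{(i)})+\beta_n$. Deleting the free indices and then restoring the rows of $H_s$, we obtain
\begin{equation}\label{hyb}
\E w(M)\le C(\E w(H_s)+\beta_n),\qquad M\in\cW_s.
\end{equation}
Off the event above, we use $\Gamma_i\le4n$ and $\E[|X|^p;|X|>n]\le\beta_n$. It follows that
\begin{equation}\label{mom}
\E\big[(\Gamma_i^p+|X|^p)\,w(M)\big]\le C\big(\E w(H_s)+n^p\beta_n\big),\qquad M\in\cW_s.
\end{equation}

\emph{Step 2: expansion in one entry.}
Where the cutoff is not locally constant, we have $Y\le0$. Lemma~\ref{der} therefore gives
\begin{equation}\label{derF}
|\partial^\alpha F(M)|\le C\max_{i\in J}\Gamma_i(M)^C\,w(M)
\end{equation}
for derivatives of positive order. Only orders up to nine will be used.

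Let $M\in\cW_s$ have size $n$, and let $i$ be a free index. For $\alpha$ of any order, including zero,
\begin{equation}\label{taylor}
\E\,\partial^\alpha F(M)=\sum_{k=0}^l\frac{\E M_{ij}^k}{k!}\,\E\,\partial_{ij}^k\partial^\alpha F(M^{[ij]})+O(n^{-(l+1)/2}A_s).
\end{equation}
Indeed, the integral remainder involves the matrices $M^{[ij]}+uM_{ij}\Delta_{ij}$ with $0\le u\le1$. These belong to $\cW_s$, so \eqref{derF} and \eqref{mom} apply, with $X=\sqrt nM_{ij}$.

\emph{Step 3: cancellation by symmetry.}
We claim that
\begin{equation}\label{third}
\E\,\partial_{ij}^3F(H_s^{[ij]})=O(n^{-1}A_s),\qquad i\ne j.
\end{equation}
Take $(i,j)=(1,2)$ as the free indices, and put $M=H_s^{[12]}$. Let $U_k$ be the diagonal matrix that changes the sign of the $k$th coordinate. The function $F$ is invariant under conjugation by $U_1$, so $\partial_{12}^3F$ changes sign under it. Thus
\[
2\,\E\,\partial_{12}^3F(M)=\E\,(\partial_{12}^3F)(M)-\E\,(\partial_{12}^3F)(U_1MU_1).
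\]
Pass from $M$ to $U_1MU_1$ by changing the signs of $M_{13},\dots,M_{1n}$ one at a time. Each change preserves the first two moments. By \eqref{taylor} with $l=3$,
\[
|\E\,\partial_{12}^3F(M)|\le Cn^{-3/2}\sum_{k\ge3}|\E\,\partial_{1k}^3\partial_{12}^3F(M_k)|+Cn^{-1}A_s
\]
for certain $M_k\in\cW_s$ with the same free indices. For $k\ge3$, the function $\partial_{1k}^3\partial_{12}^3F$ changes sign under conjugation by $U_2$. The same argument in the second row, now with $l=2$, shows that its expectation is $O(n^{-1/2}A_s)$. This proves \eqref{third}.

\emph{Step 4: conclusion.}
The derivative of $\E F(H_s)$ is a sum over $i\le j$. Each term is the difference of the two expectations obtained by giving the entry $(i,j)$ its law in $H$ and its law in $H_0$. Apply \eqref{taylor} with $l=4$ off the diagonal and $l=2$ on it. By \eqref{third}, the third moments contribute $O(n^2n^{-3/2}n^{-1}A_s)$. This gives \eqref{expand}, and the bound $O(A_s)$ follows from \eqref{derF} and \eqref{mom}.

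Finally, $0\le\E w(H_s)-\E F_\omega(H_s)\le\beta_n$. Gronwall's inequality for $\E F_\omega(H_s)$, together with \eqref{hyb}, gives \eqref{gron}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s3}

The only input about the bulk of the spectrum is the following macroscopic estimate.

\begin{lemma}\label{reg}
There is a sequence $\delta_n\to0$, depending only on $K$, with the following property. Call a matrix \emph{regular} if its empirical spectral measure is within $\delta_n$ of the semicircle law in the Wasserstein-$1$ distance. Then each $M\in\cW$, and each of its minors $M^{(i)}$, is regular with probability at least $1-e^{-n^{3/2}}$.
\end{lemma}

Put $z_b=b+1/b$ for $b<1$ and $z_b=2$ for $b\ge1$. Uniformly over regular $M$, and for fixed $b$ and $\eta>0$,
\begin{equation}\label{regular}
\begin{gathered}
\lambda_1\ge2-o(1),\qquad n^{-1}\tr G_M(z)=m(z)+o(1)\quad\text{for }z\ge(\lambda_1\vee2)+\eta,\\
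\Lambda_b\le(\lambda_1\vee z_b)+o(1).
\end{gathered}
\end{equation}
For the second statement, integrate the Lipschitz function $u\mapsto1/((z-u)\vee\eta)$. The third follows because $m(z_b+\eta)<b$.

We also need two facts about the GOE.

\begin{lemma}\label{goe}
{\rm(i)} For every $a>0$ there are $\varepsilon,C>0$ such that, for $E=2+xn^{-2/3}$ with $0\le x\le\varepsilon n^{2/3}$,
\[
\E e^{-an|\lambda_1(H_0)-E|}\le C(1+x)^{1/2}n^{-1/3}p_n(E).
\]

{\rm(ii)} Let $E_n\to E>2$, $\tau=I'(E)<a$, $m(E)<b\le3/2$ and $z_0<E$. Suppose that $z_0>z_b$ or $b=3/2$. Put $d_b=1/(b-m(E))$. If $g$ is continuous and $|g(y)|\le C(1\wedge e^{ay})$, then
\[
\frac{\E\big[g(n(\Lambda_b(H_0)-E_n));\ \Lambda_b(H_0)\ge z_0\big]}{p_n(E_n)}\to\int_{\mathbb R}g(y)\,\tau e^{-\tau(y-d_b)}\,dy.
\]
\end{lemma}

We use the Hanson--Wright inequality in the form of \citet{RV}. If $X$ has independent centered sub-Gaussian coordinates, then
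\begin{equation}\label{HW}
\P(|X^TBX-\E X^TBX|>t)\le2\exp\{-c\min(t^2/\|B\|_{\rm HS}^2,\ t/\|B\|)\},
\end{equation}
where $c$ depends only on the sub-Gaussian constant.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Take $b=3/2$, $z_0=1.9$ and $E\in[2,2.1]$, and write $\Lambda=\Lambda_b$. Let $a\le c_K/4$ be a small constant, to be chosen. Put $f(y)=(1+e^{-ay})^{-1}$ and $\omega=f(1-f)$, so that $e^{-a|y|}/4\le\omega(y)\le e^{-a|y|}$. By Lemma~\ref{reg} and \eqref{regular}, $\beta_n\le2e^{-n^{3/2}}$.

\emph{Step 1: the soft edge.}
Since $|1_{\{\Lambda>E\}}-F_f|\le2w$, Proposition~\ref{prop} gives
\begin{equation}\label{soft}
|\P(\Lambda(H)>E)-\P(\Lambda(H_0)>E)|+\E w(H)\le C(\E w(H_0)+e^{-n}).
\end{equation}
By \eqref{LR} and \eqref{regular}, $\P(\Lambda(H_0)>2.05)\le Ce^{-cn}$. Taking $E=2.1$ in \eqref{soft}, we find that
\begin{equation}\label{far}
\P(\Lambda(M)>2.1)\le Ce^{-cn},\qquad M\in\{H_0,H\}.
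\end{equation}

\emph{Step 2: the distance to the largest eigenvalue.}
Let $M\in\{H_0,H\}$ and $\ell=n(\Lambda-\lambda_1)$, so that $\ell\le n$. We claim that for $1\le L\le n$,
\begin{equation}\label{ell}
\E[w(M);\ \ell\ge L,\ \Lambda\le2.1]\le Ce^{-c_1L}\,\E w(M)+C\beta_n,
\end{equation}
where $c_1>0$ does not depend on $a$.

Put $\eta=0.01$. For an index $i$, let $z'=\Lambda(M^{(i)})$ and $R_0=G_{M^{(i)}}(z')$, and let $h$ be the $i$th column of $M$ without its diagonal entry. Call $i$ \emph{bad} if at least one of the following holds:
\[
z'<z_0;\qquad T_i>\eta L;\qquad M_{ii}<-\eta;\qquad\|R_0\|\le2n/L\ \text{ and }\ h^TR_0h<\tfrac32-\eta.
\]
The conditional mean of $h^TR_0h$ is $3/2$, and $\|R_0\|_{\rm HS}^2\le\frac32n\|R_0\|$. By Lemma~\ref{row} and \eqref{HW}, $\P(i\text{ is bad}\mid M^{(i)})\le Ce^{-2c_1L}$ on $\{z'\ge z_0\}$. The Cauchy--Schwarz inequality and \eqref{cond} then bound $\E[w(M);\,i\text{ is bad}]$ by the right-hand side of \eqref{ell}.

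Suppose that $\ell\ge L$, $\Lambda\le2.1$ and $i$ is not bad. Then $\Lambda-z'\le\eta L/n$, so $\|R_0\|\le2n/L$ by interlacing. Hence $G_{M^{(i)}}(\Lambda)\ge R_0/(1+2\eta)$, and Schur's formula gives
\[
0<\frac1{G_M(\Lambda)_{ii}}=\Lambda-M_{ii}-h^TG_{M^{(i)}}(\Lambda)h\le2.11-\frac{1.49}{1.02}<0.65.
\]
The diagonal entries of $G_M(\Lambda)$ are positive and sum to $3n/2$. Therefore at least $n/40$ indices are bad. Averaging over $i$ proves \eqref{ell}.

\emph{Step 3: conclusion.}
Fix $a\le\min(c_K/4,c_1/2)$. If $\lambda_1\le E<\Lambda$, then $0<Y\le\ell$, so $4e^{a\ell}w\ge1$. Summing \eqref{ell} over integer $L$, and using \eqref{far} and \eqref{soft}, we get
\[
\P(\lambda_1(M)\le E<\Lambda(M))\le C(\E w(H_0)+e^{-cn}),\qquad M\in\{H_0,H\}.
\]
Next, take $M=H_0$ in \eqref{ell}, with a constant $L$ so large that $Ce^{-c_1L}\le1/2$. This gives $\E w(H_0)\le C\E e^{-an|\lambda_1(H_0)-E|}+Ce^{-cn}$. Combining these two bounds with \eqref{soft} and Lemma~\ref{goe}(i),
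\[
|\P(\lambda_1(H)>E)-p_n(E)|\le C(1+x)^{1/2}n^{-1/3}p_n(E)+Ce^{-cn}.
\]
By \eqref{LR}, the first term absorbs the second when $\varepsilon$ is small.
\end{proof}

We now prepare for part (b). Define $E_*$ by requiring that, for $E\ge2$,
\begin{equation}\label{Estar}
E<E_*\iff I'(E)<\max\Big\{c_K,\frac12\Big(\frac EK-m(E)\Big)\Big\}.
\end{equation}
The inequality $2I'(E)<E/K-m(E)$ is equivalent to $(K-1)\theta(E)^2<1$. So \eqref{Estar} defines an interval, and $E_*$ has the stated properties.

By passing to subsequences, it suffices to treat levels $E_n\to E\in[2,E_*)$ with $\kappa_n\to\kappa$ and $\sigma_n^2\to\sigma^2$. The case $E=2$ follows from part (a), so let $E>2$. Write $\theta=\theta(E)$, $m=m(E)$, $\tau=I'(E)$ and $p_n=p_n(E_n)$. From now on $Y$ is centered at $E_n$, and
\[
\omega(y)=(1+e^{-ay})^{-1}.
\]
Call $(a,b,z_0)$ \emph{admissible for $E$} if
\[
m(E)<b<1,\qquad z_b<z_0<E,\qquad I'(E)<a<r(b,z_0).
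\]
Since $z_b\uparrow E$ as $b\downarrow m$, \eqref{Estar} allows us to fix $a$ and $b_0\in(m,1)$ with $\tau<a<r(b_0,z_{b_0})$. Then $(a,b,z_0)$ is admissible for all $b\in(m,b_0]$ and $z_0\in(z_b,E)$, and the constants of Section~\ref{s2} are uniform over these choices. Note also that $a<\theta/2$.

\begin{lemma}\label{bdry}
For each admissible triple, there is $c>0$ such that $\beta_n\le e^{-cn}p_n$ for large $n$.
\end{lemma}

By this lemma, \eqref{gron} and Lemma~\ref{goe}(ii), we have $\sup_{M\in\cW}\E w(M)\le Cp_n$. Replacing $\omega$ by $\omega(\cdot-y)$ changes $\beta_n$ by a factor of at most $e^{a|y|}$. The same argument therefore gives
\begin{equation}\label{tail}
\limsup_{n\to\infty}\ \sup_{M\in\cW}\frac{\P(\Lambda_b(M)\ge E_n+y/n)}{p_n}\le Ce^{-\tau(y-d_b)},
\end{equation}
with $C$ independent of $y\in\mathbb R$ and $b\in(m,b_0]$.

Now fix $b=b_0$, an admissible $z_0$, and $d=d_b$. The next two lemmas hold along arbitrary sequences of values of $s$ and of pairs of indices, and hence uniformly in both. We label the pair $(1,2)$. The first lemma says that, under the changed measure, the top eigenvalue is isolated on the scale $1/n$ and its eigenvector is delocalized.

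\begin{lemma}\label{one}
Let $M$ be $H_s$ or $H_s^{(12)}$. Put $e_k=n(\Lambda_b(M)-\lambda_k(M))$, and let $u$ be a unit eigenvector for $\lambda_1(M)$. Under the measures $\nu_n=p_n^{-1}w(M)\,d\P$, which have bounded mass, $Y(M)$ is tight. Moreover,
\[
e_1\to d,\qquad e_2\to\infty,\qquad\|u\|_\infty\to0\qquad\text{in $\nu_n$-measure}.
\]
\end{lemma}

Let $\xi$ be a standard normal vector in $\mathbb R^2$. For $\Delta\in\{\Delta_{12},\Delta_{11}\}$, also viewed as a $2\times2$ matrix, put
\[
q_\Delta(t)=\xi^T(\theta-t\Delta)^{-1}\xi,\qquad P_{\Delta,k}f(y)=\partial_t^k\,\E f(y+q_\Delta(t))\big|_{t=0}.
\]
For $k=0$, this operator does not depend on $\Delta$, and we write it as $P_0$.

\begin{lemma}\label{two}
Let $f$ be a test function, let $N\in\{H_s,H_s^{[12]},H_s^{[11]}\}$, and let $M=H_s^{(12)}$. For $0\le k\le4$,
\[
\E\,\partial_t^kF_f(N+t\Delta)\big|_{t=0}=\E\big[P_{\Delta,k}f(Y(M));\ \Lambda_b(M)\ge z_0\big]+o(p_n).
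\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Fix $f\in C_c^\infty(\mathbb R)$, and put $\hat f(\zeta)=\int e^{-\zeta y}f(y)\,dy$. For $\varphi$ bounded and holomorphic in a neighborhood of the strip $0\le\operatorname{Re}\zeta\le a$, define
\[
f^\varphi(y)=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=0}e^{\zeta y}\varphi(\zeta)\hat f(\zeta)\,d\zeta,\qquad\langle\varphi\rangle_s=\frac{\E F_{f^\varphi}(H_s)}{p_n}.
\]
Moving the contour to $\operatorname{Re}\zeta=a$ shows that $f^\varphi$ and all its derivatives are $O(1\wedge e^{ay})$. Thus $f^\varphi$ is a test function. Moving it to $\operatorname{Re}\zeta=\tau$ and using Fourier inversion gives
\begin{equation}\label{lap}
\int f^\varphi(y)e^{-\tau y}\,dy=\varphi(\tau)\hat f(\tau).
\end{equation}

For imaginary $\zeta$ and small real $t$,
\[
\frac{\E e^{\zeta q_\Delta(t)}}{\E e^{\zeta q_\Delta(0)}}=\left(\frac{1-t^j\theta^{-j}}{1-t^j(\theta-2\zeta)^{-j}}\right)^{1/2},
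\]
where $j=2$ for $\Delta_{12}$ and $j=1$ for $\Delta_{11}$. The coefficient of $t^{2j}$ on the right is
\[
\Psi_j(\zeta)=\tfrac18\big\{3(\theta-2\zeta)^{-2j}-2\theta^{-j}(\theta-2\zeta)^{-j}-\theta^{-2j}\big\}.
\]
This function is bounded and holomorphic near the strip, because $a<\theta/2$. Consequently,
\[
P_{\Delta_{12},4}f^\varphi=24P_0f^{\Psi_2\varphi},\qquad P_{\Delta_{11},2}f^\varphi=2P_0f^{\Psi_1\varphi}.
\]
Apply Lemma~\ref{two} to each side, using $k=0$ and $N=H_s$ on the right. Uniformly in $i\ne j$, we obtain
\[
p_n^{-1}\E\,\partial_{ij}^4F_{f^\varphi}(H_s^{[ij]})=24\langle\Psi_2\varphi\rangle_s+o(1),\qquad
p_n^{-1}\E\,\partial_{ii}^2F_{f^\varphi}(H_s^{[ii]})=2\langle\Psi_1\varphi\rangle_s+o(1).
\]
Since $A_s=O(p_n)$, Proposition~\ref{prop} now gives
\[
\frac d{ds}\langle\varphi\rangle_s=\langle\Theta\varphi\rangle_s+o(1),\qquad\Theta=\frac\kappa2\Psi_2+(\sigma^2-2)\Psi_1.
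\]
It follows that the derivative of $s\mapsto\langle e^{(1-s)\Theta}\rangle_s$ tends to zero for each $s$. By Proposition~\ref{prop}, this derivative is also uniformly bounded. Hence $\langle1\rangle_1-\langle e^\Theta\rangle_0\to0$.

Replacing the cutoff $\chi$ by the indicator of $\{\Lambda_b\ge z_0\}$ costs $O(\beta_n)=o(p_n)$. So Lemma~\ref{goe}(ii) and \eqref{lap} yield
\[
\frac{\E f(Y(H))}{p_n}\to e^{\Theta(\tau)}\int f(y)\,\tau e^{-\tau(y-d)}\,dy .
\]
This holds for all $f\in C_c^\infty(\mathbb R)$. Together with \eqref{tail}, it implies
\[
\P(Y(H)>y)/p_n\to e^{\Theta(\tau)}e^{-\tau(y-d)},\qquad y\in\mathbb R .
\]
Finally, $\{\lambda_1(H)>E_n\}=\{Y(H)>e_1\}$, where $e_1>0$, and $w\ge1/2$ on $\{Y>0\}$. Lemma~\ref{one} thus gives $\P(\lambda_1(H)>E_n)/p_n\to e^{\Theta(\tau)}$. Since $\theta-2\tau=1/\theta$, we have $\Psi_j(\tau)=(3\theta^{2j}-2-\theta^{-2j})/8$. This proves \eqref{exact}.
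\end{proof}

\section{Proofs of Lemmas}\label{s4}

\begin{proof}[Proof of Lemma~\ref{row}]
Condition on $M^{(i)}$, and suppose that $z'=\Lambda_b(M^{(i)})\ge z_0$. Let $h$ be the $i$th column of $M$ without its diagonal entry. For $y\ge1$, put $\rho=y/n$, $z=z'+\rho$, and
\[
R_0=G_{M^{(i)}}(z'),\quad R=G_{M^{(i)}}(z),\quad D=\tr R_0-\tr R=\rho\tr R_0R,\quad B=R+R^2/D.
\]
Chebyshev's sum inequality gives $D\ge\rho b\tr R=\rho b(bn-D)$, that is, $1/D\le1/(b^2y)+1/(bn)$. Let $\eta>0$ be a constant, to be chosen. There is a constant $y_0\ge10$ such that $1/D\le\eta$ for $y\ge y_0$. Let $T_i$ be the smallest integer $y\ge y_0$ for which
\begin{equation}\label{good}
M_{ii}+h^TBh\le z-\eta.
\end{equation}

\emph{Consequences of \eqref{good}.}
The Schur complement $S=z-M_{ii}-h^TRh$ satisfies $S\ge\eta$ and $S\ge(1+h^TR^2h)/D$. Hence $z>\lambda_1(M)$ and
\[
\tr G_M(z)=\tr R+\frac{1+h^TR^2h}S\le\tr R+D=bn.
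\]
Thus $\Lambda:=\Lambda_b(M)$ lies in $[z',z]$, which is the first assertion. Also,
\[
G_M(z)_{ii}=\frac1S\le\frac1\eta,\qquad(G_M(z)^2)_{ii}=\frac{1+h^TR^2h}{S^2}\le\frac D\eta.
\]
By \eqref{basic}, $G_M(\Lambda)\le(1+by)G_M(z)$ and $R_0\le(1+by)R$, and in each inequality the two matrices commute. By interlacing,
\[
D\le\rho(1+by)\tr R^2\le\rho(1+by)\tr G_M(\Lambda)^2.
\]
Therefore $\Gamma_i\le1+\eta^{-1}(1+by)+\eta^{-1}y(1+by)^3$, which is the second assertion.

\emph{The spectrum of $B$.}
Let $g_k=z'-\lambda_k(M^{(i)})$, $t_k=g_k/(g_k+\rho)$ and $\pi_k=\rho/(Dg_k(g_k+\rho))$. Then $\sum_k\pi_k=1$, and the eigenvalues of $1-\rho B$ are $t_k(1-\pi_k)\ge0$. Since also $D\ge\rho\tr R^2$, we have
\begin{equation}\label{B}
\|B\|\le n/y,\qquad\tr B\le n(b+1/y).
\end{equation}
For $0<\gamma<1$, we have $1-\gamma+\gamma t_k(1-\pi_k)\ge t_k(1-\gamma\pi_k)$. It follows that
\begin{equation}\label{det}
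\det(1-\gamma\rho B)\ge(1-\gamma)\prod_k(1+\rho/g_k)^{-1}\ge(1-\gamma)e^{-by}.
\end{equation}

\emph{The rate $c_K$.}
Take $\eta=0.1$. If \eqref{good} fails, then $M_{ii}>0.1+\rho$ or $h^TBh>1.7$. The first event has probability at most $e^{-n(0.1+\rho)^2/(4K)}\le e^{-y/(10K)}$. By \eqref{B}, $\E h^TBh\le1.6$, $\|B/n\|\le1/y$ and $\|B/n\|_{\rm HS}^2\le1.6/y$. So \eqref{HW} shows that \eqref{good} fails with probability at most $3e^{-c_Ky}$, for some $c_K\in(0,1/2]$ depending only on $K$.

\emph{The rate $(z_0/K-b)/2$.}
Let $Z$ be an independent standard normal vector, and let $V\ge0$ be a matrix with $\|V\|<1$. Gaussian linearization and \eqref{ass} give
\begin{equation}\label{lin}
\E e^{nh^TVh/(2K)}=\E e^{\sqrt{n/K}\,\langle V^{1/2}Z,h\rangle}\le\E e^{Z^TVZ/2}=\det(1-V)^{-1/2}.
\end{equation}
Take $V=\gamma\rho B$, and apply the exponential Markov inequality with parameter $\gamma y/(2K)$. By \eqref{det}, the probability that \eqref{good} fails is at most
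\[
\frac1{\sqrt{1-\gamma}}\exp\Big\{-\frac{\gamma y(z'+\rho-\eta)}{2K}+\frac{\gamma^2y\rho}{4K}+\frac{by}2\Big\}
\le\frac1{\sqrt{1-\gamma}}\exp\Big\{-\frac y2\Big(\frac{\gamma(z_0-\eta)}K-b\Big)\Big\}.
\]
Choosing $\gamma$ close to $1$ and $\eta$ small gives any rate below $(z_0/K-b)/2$. We use whichever of the two rates is larger.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{der}]
The function $Y$ solves $\Phi(Y,M)=bn$, where $\Phi(y,M)=\tr G_M(E+y/n)$. At the solution, put $V=-\partial_y\Phi=n^{-1}\tr G^2$ and $\Gamma=\max_{i\in J}\Gamma_i$. The matrix $G$ is positive definite and $\|G\|\le bn$. So, for $i,j\in J$ and $k\ge0$,
\[
|(G^{1+k})_{ij}|\le(bn)^k\Gamma,\qquad|(G^{2+k})_{ij}|\le(bn)^k\Gamma V,\qquad|\partial_y^{k+1}\Phi|\le(k+1)!\,b^kV.
\]
A derivative $\partial^{\alpha'}\Phi$ of order $l'\ge1$ is a bounded sum of products of one entry of $G^2$ and $l'-1$ entries of $G$, all with indices in $J$. Each further derivative in $y$ raises one power of $G$ and supplies a factor $1/n$. Hence $|\partial_y^k\partial^{\alpha'}\Phi|\le C\Gamma^{l'}V$. By implicit differentiation, $\partial^\alpha Y$ is a universal polynomial in the ratios $\partial_y^k\partial^{\alpha'}\Phi/V$ with $1\le k+l'\le l$. The lemma follows.
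\end{proof}

\begin{proof}[Proof of Lemma~\ref{reg}]
Fix $\delta>0$. Form $M'$ by setting the diagonal and the free rows to zero, and by truncating the other entries of $\sqrt nM$ at a large constant and then centering and standardizing them. The squared entries of $\sqrt n(M-M')$ are uniformly sub-exponential. All but $O(n)$ of them have mean at most $\delta^2/4$, if the constant is large enough. By the Bernstein and Hoffman--Wielandt inequalities, the spectral measures of $M$ and $M'$ are within $\delta$ of each other, except with probability $e^{-cn^2}$.

The entries of $\sqrt nM'$ are bounded. For each convex Lipschitz function $g$, the concentration inequality of \citet[Theorem~1.1]{GZ} shows that a fixed deviation of $n^{-1}\tr g(M')$ from its mean has probability at most $Ce^{-cn^2}$. By Wigner's theorem for triangular arrays, the mean converges to the semicircle integral, uniformly over our class. Finitely many functions $(u-t)_+$ and $(t-u)_+$ control the Wasserstein-$1$ distance to the semicircle law up to $\delta$.

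So the distance for $M$ exceeds $2\delta$ with probability at most $Ce^{-cn^2}$, where $c$ and $C$ depend only on $\delta$ and $K$. The same proof applies to $M^{(i)}$. Now let $\delta=\delta_n$ decrease slowly enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bdry}]
\emph{Step 1: one row rarely causes a macroscopic jump.}
There is $c>0$ such that, for fixed $2\le u\le z\le E$ and uniformly in $M\in\cW$,
\begin{equation}\label{jump}
\P(\lambda_1(M)\ge z\mid M^{(i)})\le\exp\{-n[I(z)-I(u)+c(z-u)]+o(n)\}
\end{equation}
whenever $M^{(i)}$ is regular and $\lambda_1(M^{(i)})\le u$. We may assume that $u<z$.

If $I'(E)<c_K$, apply Lemma~\ref{row} with $b=3/2$, $z_0=1.9$ and $a'\in(I'(E),c_K)$. This gives \eqref{jump}, because $1.9\le\Lambda_{3/2}(M^{(i)})\le u+o(1)$ by \eqref{regular}.

Otherwise, by \eqref{Estar}, the decreasing function $\frac12(t/K-m(t))-I'(t)$ is at least some $c>0$ on $[2,E]$. Take $u'\in(u,z)$, $\rho=z-u'$ and $R=G_{M^{(i)}}(z)$. The event in \eqref{jump} is $\{M_{ii}+h^TRh\ge z\}$. By \eqref{lin} with $V=\rho R$, its probability is at most
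\[
\exp\Big\{-\frac{n\rho z}{2K}+\frac{n\rho^2}{4K}\Big\}\det(1-\rho R)^{-1/2}
=\exp\Big\{-\frac n2\int_{u'}^z\Big(\frac tK-\frac1n\tr G_{M^{(i)}}(t)\Big)dt\Big\}.
\]
Use \eqref{regular}, and let $u'\downarrow u$.

\emph{Step 2: reduction to a logarithmic bound.}
Consider the statement
\begin{equation}\label{upper}
\sup_{M\in\cW}\P(\lambda_1(M)\ge u)\le e^{-nI(u)+o(n)}.
\end{equation}
Suppose that it holds for every $u\in[2,z_0]$. By interlacing, it then holds for the minors $M^{(i)}$ too.

In estimating $\beta_n$, we may restrict to regular $M$ and $M^{(i)}$. Since $z_0>z_b$, \eqref{regular} gives $\Lambda_b(M)\le\lambda_1(M)+o(1)$ on $\{\Lambda_b(M)\ge z_0\}$. Partition the ranges of $\lambda_1(M^{(i)})\vee2$ and $\lambda_1(M)\wedge E$ into finitely many short intervals, and apply \eqref{upper} and \eqref{jump}. Letting the mesh tend to zero, we obtain
\[
\liminf_{n\to\infty}\Big(-\frac1n\log\beta_n\Big)\ge\min_{2\le u\le z_0\le z\le E}\{I(z)+c(z-u)+a(E-z)\}.
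\]
By convexity, $I(z)\ge I(E)-\tau(E-z)$. So the minimum is at least $I(E)+\min(c,a-\tau)(E-z_0)$. Since $p_n=e^{-nI(E)+o(n)}$, this is the conclusion of the lemma.

\emph{Step 3: proof of \eqref{upper} on $[2,E_*)$.}
We use Section~\ref{s2} with the level equal to $u>2$. Whenever $\beta_n\le e^{-cn}p_n(u)$ and Lemma~\ref{goe}(ii) applies, \eqref{gron} gives
\[
\P(\lambda_1(M)\ge u)\le2\,\E w(M)\le Cp_n(u),\qquad M\in\cW,
\]
and hence \eqref{upper}.

If $I'(u)<c_K$, we may take $b=3/2$, $z_0=1.9$ and $a\in(I'(u),c_K)$, for which $\beta_n\le2e^{-n^{3/2}}$. So \eqref{upper} holds on a maximal interval $[2,u_1)$ with $u_1>2$.

Suppose that $u_1<E_*$, and choose a triple admissible for $u_1$. It is admissible for all $u$ near $u_1$, and $z_0<u_1$. Step 2 therefore applies at these levels and yields \eqref{upper} for them. This contradicts the maximality of $u_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{one}]
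Tightness from above follows from \eqref{tail}. For tightness from below, take $a_1\in(\tau,a)$. For $y\le0$, we have $\omega(y)\le2e^{(a-a_1)y}(1+e^{-a_1y})^{-1}$, and $(a_1,b,z_0)$ is admissible. Hence $\nu_n(Y<-L)\le Ce^{-(a-a_1)L}$.

We may thus assume that $M$ is regular and $|Y|\le L$. Take $b'\in(m,b)$ so close to $m$ that $t=3d_{b'}/2\ge\max(100L,16d)$. By \eqref{tail} applied to $b'$, we have $\Lambda_{b'}(M)<E_n+t/n$ outside a set of $\nu_n$-measure at most $Ce^{-\tau t/3}+o(1)$.

Let $\mathcal K=\{k:\lambda_k>(2+E)/2\}$. By regularity, the eigenvalues outside $\mathcal K$ contribute $m+o(1)$ to $n^{-1}\tr G_M(z)$ when $z\to E$. Evaluating at $z=\Lambda_b$ and at $z=E_n+t/n$, we get
\[
\sum_{k\in\mathcal K}\frac1{e_k}=\frac1d+o(1),\qquad\sum_{k\in\mathcal K}\frac1{e_k+t-Y}\le\frac3{2t}+o(1).
\]
Two indices with $e_k\le t/4$ would contribute at least $2/(1.26t)>3/(2t)$ to the second sum. So there is at most one such index. For the others, $1/e_k\le5.04/(e_k+t-Y)$, so they contribute at most $8/t$ to the first sum. As $8/t<1/d$, we conclude that
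\[
e_1\le t/4<e_2,\qquad|1/e_1-1/d|\le8/t+o(1).
\]
Let $n\to\infty$, then $b'\downarrow m$, and then $L\to\infty$. This proves the claims about $e_1$ and $e_2$.

Finally, $u_k^2\le(\Lambda_b-\lambda_1)G_{kk}\le e_1\Gamma_k/n$. By \eqref{mom} with $p=4$, we have $\nu_n(\max_k\Gamma_k>\sqrt n)\le C/n$. Hence $\|u\|_\infty\to0$ in $\nu_n$-measure.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{two}]
Put $Q=\partial_t^kF_f(N+t\Delta)|_{t=0}$. For the present weight, $|f|\le C\omega$ on all of $\mathbb R$. So $|Q|\le C(\Gamma_1+\Gamma_2)^Cw(N)$, including when $k=0$.

Splitting according to whether $\Lambda_b(N^{(1)})<z_0$, and using \eqref{cond}, we find that
\[
\E[|Q|;\ \Lambda_b(M)<z_0]\le n^C\beta_n=o(p_n).
\]
On $\{\Lambda_b(M)\ge z_0\}$, two applications of \eqref{cond} give $\E[|Q|\mid M]\le Cw(M)$, and Lemma~\ref{row} gives $\E[Q^2\mid M]\le C$. Also $|P_{\Delta,k}f|\le C\omega$, since $a<\theta/2$.

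By Lemma~\ref{one}, it therefore suffices to consider a deterministic sequence of minors $M$ with $Y(M)\to y$, $e_1\to d$, $e_2\to\infty$ and $\|u\|_\infty\to0$. We must show that, given these minors, $Q$ converges in distribution to $\partial_t^kf(y+q_\Delta(t))|_{t=0}$.

Let $z=\Lambda_b(M)+v/n$, with $v$ in a compact subset of $\{\operatorname{Re}v>-d/2\}$. Write
\[
G_M(z)=\frac{n\,uu^T}{e_1+v}+R(v).
\]
The nonzero eigenvalues of $R(v)$ are $n/(e_j+v)=(1+o(1))\,n/e_j$, uniformly in $j\ge2$. Moreover, $n^{-1}\tr R(0)=b-1/e_1\to m$ and $\|R(0)\|=o(n)$. Hence $\|R(0)\|_{\rm HS}=o(n)$.

Let $h_1$ and $h_2$ be the first two columns of $N$ without their first two entries. By Chebyshev's inequality, $h_i^TR(0)h_j\to m\delta_{ij}$ in probability. By the Cauchy--Schwarz inequality, the same holds for $R(v)$, uniformly in $v$. Since $\|u\|_\infty\to0$, the central limit theorem gives $\sqrt n(h_1^Tu,h_2^Tu)\Rightarrow\xi$. The upper left $2\times2$ block of $N$ tends to zero in probability. By Skorokhod's theorem, we may take all these limits to be almost sure.

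The $2\times2$ Schur complement of $z-M$ in $z-N-t\Delta$ then satisfies
\[
S(v,t)\to\theta-t\Delta-\frac{\xi\xi^T}{d+v},
\]
because $E-m=\theta$. The limit is positive definite at $(v,t)=(q_\Delta(0),0)$, and its determinant is $\det(\theta-t\Delta)\,(1-q_\Delta(t)/(d+v))$. So, uniformly in a complex neighborhood of this point,
\[
\frac1n\tr(z-N-t\Delta)^{-1}=\frac1n\tr G_M(z)+\partial_v\log\det S(v,t)\to m+\frac1{d+v-q_\Delta(t)}.
\]
The limit equals $b=m+1/d$ at $v=q_\Delta(t)$, and this root is simple. By Rouch\'e's theorem, the corresponding root $v_n(t)$ for finite $n$ is holomorphic near $t=0$, and it converges to $q_\Delta(t)$ with all derivatives.

For small real $t$, the root is real and $S(v_n(t),t)$ is positive definite. Thus the corresponding $z$ exceeds $\lambda_1(N+t\Delta)$, and $Y(N+t\Delta)=Y(M)+v_n(t)$. The cutoff equals $1$ there, so $Q$ has the required limit.
\end{proof}

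\appendix
\section{Appendix}

Besides \eqref{LR}, \eqref{LDP} for the GOE, and the Tracy--Widom limit, we use two known results.

The first is the inequality of \citet{Ehr}. If $\gamma$ is a Gaussian measure and $\Phi$ is the standard normal distribution function, then $\Phi^{-1}\circ\gamma$ is concave under Minkowski convex combinations of convex sets. Since $\lambda_1$ is a convex function, $\psi_n=\Phi^{-1}(1-p_n)$ is concave. The hazard rate of $\lambda_1(H_0)$ is
\begin{equation}\label{haz}
-\frac{p_n'}{p_n}=\psi_n'\,\frac{\Phi'(\psi_n)}{1-\Phi(\psi_n)}.
\end{equation}

The second is the large deviation principle for the second eigenvalue, from \citet[Appendix~A]{ABC}:
\begin{equation}\label{second}
\P(\lambda_2(H_0)>z)=e^{-2nI(z)+o(n)},\qquad z>2.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{goe}(i)]
Let $\zeta=n^{2/3}(\lambda_1(H_0)-2)$ and $\psi(t)=\psi_n(2+tn^{-2/3})$. The Tracy--Widom limit gives $\psi(-2)\ge-C$, and \eqref{LR} gives $\psi(t)\le C(1+t_+)^{3/4}$ for $t\le n^{2/3}$. By concavity, $\psi'(t)\le C(1+t_+)^{-1/4}$ on $[-1,n^{2/3}]$. By \eqref{haz}, the hazard rate of $\zeta$ is at most $C(1+t_+)^{1/2}$ on this interval.

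Put $L=an^{1/3}$ and $p=\P(\zeta>x)$. We must bound $\E e^{-L|\zeta-x|}$. If $\varepsilon$ is small, the hazard rate is at most $L/2$ on $[-1,x]$. So the density of $\zeta$ at $t$ is at most
\[
C(1+x)^{1/2}p\,e^{L(x-t)/2}\quad\text{on }[-1,x],\qquad C(1+t)^{1/2}p\quad\text{on }[x,n^{2/3}].
\]
These two intervals contribute at most $C(1+x)^{1/2}p/L$. Since $p\ge ce^{-L(x+1)/2}$, the event $\{\zeta<-1\}$ contributes at most $e^{-L(x+1)}\le Cpe^{-L/2}$. The event $\{\zeta>n^{2/3}\}$ contributes at most $pe^{-cn}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{goe}(ii)]
By \eqref{LDP}, $\psi_n/\sqrt n\to\sqrt{2I}$ on $(2,\infty)$. By concavity, the derivatives converge locally uniformly as well. Then \eqref{haz} gives $-p_n'/(np_n)\to I'$ locally uniformly.

Consequently, the density of $n(\lambda_1-E_n)$ at $t$, divided by $p_n(E_n)$, tends to $\tau e^{-\tau t}$ locally uniformly, and $p_n(E_n+t/n)/p_n(E_n)\to e^{-\tau t}$. For small $\delta>0$ and some $a_1<a$, this normalized density is at most $Ce^{a_1|t|}$ on $[-2\delta n,0]$.

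Choose $\delta$ so that also $2I(E-2\delta)>I(E)$ and $m(E-\delta)<b$. By \eqref{second} and Lemma~\ref{reg}, we may assume that $H_0$ is regular and $\lambda_2\le E-2\delta$.

On $\{\Lambda_b\ge z_0\}$, \eqref{regular} gives $\Lambda_b\le\lambda_1+o(1)$ under either hypothesis on $b$ and $z_0$. So the event $\{\lambda_1\le E-\delta\}$ contributes at most
\[
\max_{2\le z\le E-\delta}e^{-n[I(z)+a(E-z)]+o(n)}\le e^{-n[I(E)+(a-\tau)\delta]+o(n)}=o(p_n(E_n)).
\]
On $\{\lambda_1>E-\delta\}$, regularity gives
\[
b=\frac1{n(\Lambda_b-\lambda_1)}+m(\Lambda_b)+o(1).
\]
Hence $n(\Lambda_b-\lambda_1)$ is bounded, and it tends to $d_b$ when $n(\lambda_1-E_n)$ stays bounded. The assertion follows by dominated convergence.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Auffinger et al.(2013)]{ABC} Auffinger, A., Ben Arous, G. and \v Cern\'y, J. (2013). Random matrices and complexity of spin glasses. \emph{Comm. Pure Appl. Math.} \textbf{66}.

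\bibitem[Augeri et al.(2021)]{AGH} Augeri, F., Guionnet, A. and Husson, J. (2021). Large deviations for the largest eigenvalue of sub-Gaussian matrices. \emph{Comm. Math. Phys.} \textbf{383}.

\bibitem[Baslingker et al.(2024)]{BBBK} Baslingker, J., Basu, R., Bhattacharjee, S. and Krishnapur, M. (2024). Optimal tail estimates in $\beta$-ensembles and applications to last passage percolation. arXiv:2405.12215.

\bibitem[Batson et al.(2012)]{BSS} Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} \textbf{41}.

\bibitem[Ben Arous et al.(2001)]{BDG} Ben Arous, G., Dembo, A. and Guionnet, A. (2001). Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} \textbf{120}.

\bibitem[Borot and Nadal(2011)]{BN} Borot, G. and Nadal, C. (2011). Right tail expansion of Tracy--Widom beta laws. arXiv:1111.2761.

\bibitem[Cook et al.(2023)]{CDG} Cook, N. A., Ducatez, R. and Guionnet, A. (2023). Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

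\bibitem[Ehrhard(1983)]{Ehr} Ehrhard, A. (1983). Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} \textbf{53}.

\bibitem[Erd\H{o}s and Xu(2023)]{EX} Erd\H{o}s, L. and Xu, Y. (2023). Small deviation estimates for the largest eigenvalue of Wigner matrices. \emph{Bernoulli} \textbf{29}, 1063--1079.

\bibitem[Erd\H{o}s et al.(2012)]{EYY} Erd\H{o}s, L., Yau, H.-T. and Yin, J. (2012). Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} \textbf{229}.

\bibitem[Fang, Liu and Shao(2021)]{FLS} Fang, X., Liu, S.-H. and Shao, Q.-M. (2021). Cram\'er-type moderate deviation for quadratic forms with a fast rate. arXiv preprint, November 2021.

\bibitem[Feldheim and Sodin(2010)]{FS} Feldheim, O. N. and Sodin, S. (2010). A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} \textbf{20}.

\bibitem[Forrester(2011)]{For} Forrester, P. J. (2011). Spectral density asymptotics for Gaussian and Laguerre $\beta$-ensembles in the exponentially small region. arXiv:1111.1350.

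\bibitem[Guionnet and Husson(2020)]{GH} Guionnet, A. and Husson, J. (2020). Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} \textbf{48}.

\bibitem[Guionnet and Zeitouni(2000)]{GZ} Guionnet, A. and Zeitouni, O. (2000). Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} \textbf{5}.

\bibitem[Hsu et al.(2012)]{HKZ} Hsu, D., Kakade, S. M. and Zhang, T. (2012). A tail inequality for quadratic forms of subgaussian random vectors. \emph{Electron. Commun. Probab.} \textbf{17}.

\bibitem[Knowles and Yin(2017)]{KY} Knowles, A. and Yin, J. (2017). Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} \textbf{169}.

\bibitem[Landon et al.(2020)]{LLM} Landon, B., Lopatto, P. and Marcinek, J. (2020). Comparison theorem for some extremal eigenvalue statistics. \emph{Ann. Probab.} \textbf{48}.

\bibitem[Ledoux and Rider(2010)]{LR} Ledoux, M. and Rider, B. (2010). Small deviations for beta ensembles. \emph{Electron. J. Probab.} \textbf{15}.

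\bibitem[Rudelson and Vershynin(2013)]{RV} Rudelson, M. and Vershynin, R. (2013). Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.} \textbf{18}.

\bibitem[Schnelli and Xu(2022)]{SX} Schnelli, K. and Xu, Y. (2022). Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices. \emph{Comm. Math. Phys.} \textbf{393}.

\bibitem[Soshnikov(1999)]{Sosh} Soshnikov, A. (1999). Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} \textbf{207}.

\bibitem[Srivastava and Vershynin(2013)]{SV} Srivastava, N. and Vershynin, R. (2013). Covariance estimation for distributions with $2+\varepsilon$ moments. \emph{Ann. Probab.} \textbf{41}.

\bibitem[Tracy and Widom(1996)]{TW} Tracy, C. A. and Widom, H. (1996). On orthogonal and symplectic matrix ensembles. \emph{Comm. Math. Phys.} \textbf{177}.

\end{thebibliography}

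\end{document}
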